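\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\LZ}{\mathcal{Z}}
\newcommand{\LY}{\mathcal{Y}}
\newcommand{\LI}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\LM}{\mathcal{M}}
\newcommand{\LH}{\mathcal{H}}
\newcommand{\LE}{\mathcal{E}}
\newcommand{\Bc}{\mathsf{B}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\bs}{\boldsymbol}
\newcommand{\SLE}{\mathrm{SLE}}
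\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Critical percolation in annulus:\\ BPZ equations and probabilities of all link patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study critical site percolation on the triangular lattice in a doubly connected domain whose two boundary components carry any number of arcs of alternating colors. We compute the scaling limit of the joint law of the pairing of the marked points, the winding of the interfaces and the number of non-contractible loops. The answer is expressed through Coulomb gas integrals of Jacobi theta functions. In particular, we obtain Cardy's formula for the annulus: the probability that an arc of the outer boundary is connected to an arc of the inner boundary is an explicit double integral. Among the infinitely many independent solutions to the annulus Belavin-Polyakov-Zamolodchikov (BPZ) equations, we identify the right ones by their behavior when two marked points collide and when the annulus becomes thin.
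\end{abstract}

\tableofcontents

\section{Introduction}
Cardy's formula~\cite{Car92}, proved by Smirnov~\cite{Smi01}, gives the limiting probability that critical percolation connects two boundary arcs of a simply connected domain. With more arcs, the connection probabilities solve the BPZ equations with $\kappa=6$ and can be written in terms of Coulomb gas integrals~\cite{Dub06,FLPW24}. The relevant solution space is then finite-dimensional. In an annulus, the equations contain a derivative in the modulus, and the solution space is infinite-dimensional. Huang, Liu and Wu~\cite{HLW26} recently computed the probability that all level lines of a Gaussian free field cross an annulus. They asked for a treatment of all connectivity patterns and of their relation to the solutions of the annulus BPZ equations. In this article, we carry this out for percolation.

\paragraph*{Annulus and its universal cover.}
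For $r>0$, the map $z\mapsto\ee^{\ii z}$ sends the strip $\{0<\Im z<r\}$ onto $\A_r=\{\ee^{-r}<|z|<1\}$. We call $\R$ the bottom side and $\R+\ii r$ the top side. A boundary point is denoted by its real part, and we remember its side. A \emph{configuration} $\bs{x}=(r;\bs\alpha,\bs\beta)$ consists of the modulus $r$, marked points $\alpha_1<\cdots<\alpha_{n_0}<\alpha_1+2\pi$ on the bottom side, and marked points $\beta_1<\cdots<\beta_{n_1}<\beta_1+2\pi$ on the top side, repeated with period $2\pi$. The numbers $n_0,n_1\ge0$ are even and we write $n_0+n_1=2N$. On each side, the boundary arcs are alternately blue and yellow. A side without marked points has a single color. Sums and products over marked points run over one period.

\paragraph*{Percolation in annulus.}
An \emph{approximation} of $\bs{x}$ is a uniformly bounded sequence of doubly connected unions of hexagons $\Omega^\delta$, of mesh $\delta\to0$ and with marked boundary vertices, together with conformal maps $\varphi^\delta:\A_{r^\delta}\to\Omega^\delta$. We require that $r^\delta\to r$, that $\varphi^\delta$ converges locally uniformly to a conformal map, and that the preimages of the marked vertices converge to the marked points. We color the boundary as in $\bs{x}$, and each hexagon of $\Omega^\delta$ blue or yellow independently with probability $1/2$. The law is denoted by $\PP^\delta$.

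The interfaces between the two colors form loops and $N$ arcs joining the marked points. We erase the contractible loops and pull back by $\varphi^\delta$. The isotopy class of the remaining curves, with fixed endpoints, is the \emph{link pattern} $\lambda$.

\paragraph*{Oriented link patterns.}
Orient the curves of a link pattern and lift them to the strip. The \emph{profile} of this orientation is the function $S$ such that $S(x)$ is the number of leftward crossings of the segment $[x,x+\ii r]$ minus the number of rightward crossings. It is $2\pi$-periodic. It jumps by $-1$ at the starting points of the arcs (\emph{sources}) and by $+1$ at their endpoints (\emph{sinks}), and it is even exactly where $x$ and $x+\ii r$ have the same color. Any integer-valued step function with these properties is called a profile. When the marked points move, a profile is transported by moving its jumps. If a bottom and a top point have the same real part, their jumps add up and we remember which of them are sources. Put
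\[
\zeta=\ee^{\ii\pi/3},\qquad \omega=\ee^{2\ii\pi/3}.
\]
For a profile $S$ and a link pattern $\lambda$, define
\begin{equation}\label{eqn::w}
w_S(\lambda)=\sum_{\text{orientations of $\lambda$ with profile }S}\zeta^{\,\#\{\text{rightward bottom-to-bottom arcs}\}-\#\{\text{rightward top-to-top arcs}\}}.
\end{equation}
Let $S_\lambda\ge0$ be the profile obtained by orienting every curve of $\lambda$ leftwards.\footnote{If a bottom and a top point have the same real part, we first shift all top points slightly, and then transport $S_\lambda$ back.} The matrix $\LM_{\lambda\mu}=w_{S_\lambda}(\mu)$ is unitriangular for the order $S_\lambda\le S_\mu$, and each entry of $\LM^{-1}=\sum_{k\ge0}(I-\LM)^k$ is a finite sum, see Section~\ref{subsec::inversion}.

\medbreak
Our results are as follows.
\begin{itemize}
\item To each profile $S$ we associate an explicit $N$-fold integral $\LZ_S$. It solves the annulus BPZ equations with $\kappa=6$ (Proposition~\ref{prop::BPZ}).
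\item The expectation of $w_S$ converges to $\LZ_S$. This gives the probability of every link pattern, for every modulus and any number of marked points (Theorem~\ref{thm::main}).
\item We deduce formulas for crossings between two arcs (Corollary~\ref{cor::cardy}). We also find the exact constant in the asymptotics of the probability that all interfaces cross, jointly with their winding (Proposition~\ref{prop::asymp}).
\end{itemize}

For an annulus without marked points, Cardy predicted the crossing probabilities and the law of the number of non-contractible loops~\cite{Car02,Car06}. Dub\'edat~\cite{Dub04} and Zhan~\cite{Zha04} described percolation interfaces in an annulus by $\SLE_6$, which led to a parabolic equation in one angular variable. Sun, Xu and Zhuang~\cite{SXZ24} proved Cardy's annulus crossing formulas using Liouville quantum gravity. Very recently, Miller and Werner~\cite{MW26} obtained annulus crossing functions by solving such a parabolic equation directly. Solutions to annulus BPZ equations with a screening integral were constructed by Byun, Kang and Tak~\cite{BKT18}. To our knowledge, no formula for the connection probabilities was available with marked arcs on both boundary components, or with more than two marked points.

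\subsection{Coulomb gas integrals and BPZ equations in annulus}

\paragraph*{Jacobi theta functions.}
With $q=\ee^{-r}$, we put $\eta=q^{1/12}\prod_{m\ge1}(1-q^{2m})$ and, in the normalization of~\cite{HLW26},
\begin{align*}
\Theta_1(r;z)&=2q^{1/4}\sin(z/2)\prod_{m\ge1}(1-q^{2m})(1-q^{2m}\ee^{\ii z})(1-q^{2m}\ee^{-\ii z}),\\
\Theta_3(r;z)&=\prod_{m\ge1}(1-q^{2m})(1-q^{2m-1}\ee^{\ii z})(1-q^{2m-1}\ee^{-\ii z}).
\end{align*}
For boundary points $p,p'$, let $E(p,p')=|\Theta_1(r;p-p')|/\eta^3$ if they are on the same side, and $E(p,p')=\Theta_3(r;p-p')/\eta^3$ otherwise. Let $H(p,p')=2\partial_p\log E(p,p')$.

\paragraph*{Coulomb gas integrals.}
Fix a profile $S$ and let $z_1,\dots,z_N$ be its sources. To $z_j$ we attach a \emph{screening point} $u_j\in(z_j,\infty)$ on the same side. The intervals $(z_j,u_j)$ and all their translates by $2\pi\Z$ are called \emph{tails}. Marked points have charge $\sigma=1$ and screening points have charge $\sigma=-2$. Define
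\[
\Psi=\prod_{\{p,p'\}}E(p,p')^{\sigma_p\sigma_{p'}/3},\qquad X=\int_0^{2\pi}S(x)\,\ud x+2\sum_{j=1}^N(u_j-z_j),
\]
where the product is over all pairs among these $3N$ points. Let $\nu_j$ be the number of marked points and of other tails that lie on the side of $z_j$ and inside $(z_j,u_j)$, translates included. Let $\nu$ be the sum of $\nu_j$ over the bottom sources minus the sum over the top sources. Let $Q$ be the number of bottom sinks minus the number of bottom sources. With $\Bc=\Gamma(1/3)^2/\Gamma(2/3)$, we define
\begin{equation}\label{eqn::Z}
\LZ_S=\frac{\sqrt{\pi/r}}{\eta\,\Bc^N}\sum_{m\ge0}\int_{z_1}^\infty\!\!\cdots\!\int_{z_N}^\infty\omega^{\nu+Qm}\,\Psi\,\Big(\ee^{-\frac{(X+4\pi m-\pi)^2}{12r}}-\ee^{-\frac{(X+4\pi m+5\pi)^2}{12r}}\Big)\,\ud u_1\cdots\ud u_N.
\end{equation}

\begin{proposition}[Annulus BPZ]\label{prop::BPZ}
The expression~\eqref{eqn::Z} converges absolutely and is smooth in the configuration. If $x_1,\dots,x_{2N}$ are the marked points, then $\LL_j\LZ_S=0$ for all $j$, where
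\begin{equation}\label{eqn::BPZ}
\LL_j=3\partial_{x_j}^2+\sum_{i\ne j}H(x_i,x_j)\partial_{x_i}-\partial_r.
\end{equation}
\end{proposition}

\subsection{Percolation in annulus and crossing probabilities}

\begin{theorem}[Probabilities of all link patterns]\label{thm::main}
Fix a configuration $\bs{x}$. For each link pattern $\lambda$, the probability $\PP^\delta[\lambda]$ converges to a limit $P_\lambda$ which does not depend on the approximation of $\bs{x}$. For every profile $S$, we have
\begin{equation}\label{eqn::main}
\sum_\lambda w_S(\lambda)P_\lambda=\LZ_S,
\end{equation}
and for every $\lambda$, we have
\begin{equation}\label{eqn::inverse}
P_\lambda=\sum_\mu\LM^{-1}_{\lambda\mu}\,\LZ_{S_\mu}.
\end{equation}
Both series converge absolutely. If $N\ge1$ and all arcs of $\lambda$ cross the annulus, then $P_\lambda=\LZ_S$, where $S$ is the profile of $\lambda$ oriented from the bottom to the top.
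\end{theorem}

For two boundary arcs, we write $\PP[I\leftrightarrow J]$ for the limiting probability that a blue path in $\Omega^\delta$ connects them.

\begin{corollary}[Cardy's formula in annulus]\label{cor::cardy}
Let $I=(\alpha_1,\alpha_2)$ be an arc of the outer boundary and $J=(\beta_1,\beta_2)$ an arc of the inner boundary. Put $R=(\alpha_1,\alpha_1+2\pi)\times(\beta_2-2\pi,\beta_2)$. Then
\begin{equation}\label{eqn::cardy}
\PP[I\leftrightarrow J]=\frac{\sqrt3}{\eta\,\Bc^2}\iint_{R\setminus(I\times J)}\Psi\;\vartheta(2u+2v-\alpha_1-\alpha_2-\beta_1-\beta_2)\,\ud u\,\ud v,
\end{equation}
where $u$ is a bottom screening point, $v$ is a top screening point, and
\[
\vartheta(X)=\sum_{k\ge1\ \mathrm{odd}}\cos\Big(\frac{k\pi}4\Big)\,\ee^{-3k^2r/16}\cos\Big(\frac{kX}4\Big).
\]
For two arcs $I=(\alpha_1,\alpha_2)$ and $I'=(\alpha_3,\alpha_4)$ of the outer boundary, we have
\begin{equation}\label{eqn::cardyhole}
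\PP[I\leftrightarrow I']=\sum_{l\in\Z}\omega^{l-1}\LZ_{S+2l},\qquad\text{where }S=-\one_{(\alpha_1,\alpha_4)}-\one_{(\alpha_2,\alpha_3)}\text{ on one period}.
\end{equation}
\end{corollary}

When $n_0=n_1=n$, let $\mathrm{cross}$ be the event that all arcs cross the annulus. On this event, let $\mathrm{wind}$ be the sum over the $n$ arcs of their horizontal displacements in the strip, from the bottom to the top.

\begin{proposition}[Asymptotic]\label{prop::asymp}
Fix $\bs\alpha,\bs\beta$ with $n_0=n_1=n\ge2$ and put $\Delta(\bs\alpha)=\prod_{i<j}|\ee^{\ii\alpha_i}-\ee^{\ii\alpha_j}|^{1/3}$. As $r\to\infty$, uniformly for complex $|p|\le1/12$,
\[
\lim_{\delta\to0}\E^\delta\big[\one_{\mathrm{cross}}\,\ee^{\ii p\,\mathrm{wind}}\big]=C_n(p)\,\Delta(\bs\alpha)\Delta(\bs\beta)\exp\Big(-\frac{n^2-1}{12}r-3p^2r\Big)\big(1+O(\ee^{-r/2})\big),
\]
where
\[
C_n(p)=\frac{3\sqrt3}4\Big(\frac{3\,\Gamma(2/3)}{2\,\Gamma(1/3)}\Big)^n\frac{\Gamma(1+\frac n3+2p)\Gamma(1+\frac n3-2p)}{\Gamma(1+\frac n2+3p)\Gamma(1+\frac n2-3p)}.
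\]
\end{proposition}

The proof of Theorem~\ref{thm::main} has three ingredients.
\begin{itemize}
\item We compute $\LZ_S$ in two degenerations: when two marked points collide, and when the annulus is thin. In the second one, the two Gaussians in~\eqref{eqn::Z} cancel each other except for the contribution of one link pattern. The estimates are uniform because the cube of the integrand is locally comparable to a Cauchy determinant.
\item We show that these two degenerations suffice. In contrast to~\cite{HLW26}, we never follow an interface to its end, which for $\kappa=6$ would involve many other degenerations. Instead, we add up the operators~\eqref{eqn::BPZ}. The sum is parabolic in all marked points, and a maximum principle reduces $N$ to $N-1$.
\item The induction starts from $N=0$, where there is no BPZ equation. We treat this case by inserting two nearby marked points, in the spirit of~\cite{Dub04,MW26}.
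\end{itemize}
Several ideas come from earlier work. The weights~\eqref{eqn::w} are a form of the Baxter-Kelland-Wu weights~\cite{BKW76}. Screening goes back to Dotsenko and Fateev~\cite{DF84}, and the difference of two Gaussians is suggested by the subtraction of null vectors in~\cite{Fel89,Car06}. Triangular systems for connection probabilities in polygons appear in~\cite{KW11,PW19}. Our passage from the lattice to the continuum follows the scheme of Barles and Souganidis~\cite{BS91}.

\subsection{Consistency with earlier formulas}
When $N=0$, a profile is a constant $m$, and $w_m=\binom j{(j+m)/2}$, where $j$ is the number of non-contractible loops. With $\tilde q=\ee^{-2\pi^2/r}$, formula~\eqref{eqn::main} gives
\[
\lim_{\delta\to0}\E^\delta[(2\cos\theta)^j]=\prod_{l\ge1}(1-\tilde q^l)^{-1}\sum_s\frac{\sin s\theta}{\sin\theta}\,\tilde q^{(s-1)(s-2)/6}.
\]
Here $s$ runs over the odd integers if the two boundaries have the same color, and over the even integers otherwise. This is the formula of~\cite{Car06}. When $I$ and $J$ fill up the two circles, \eqref{eqn::cardy} tends to $\sqrt3\,\vartheta(0)/\eta$, which is Cardy's annulus crossing formula proved in~\cite{SXZ24}. It behaves like $\sqrt{3/2}\,\ee^{-5r/48}$ for large $r$. The exponent $(n^2-1)/12$ in Proposition~\ref{prop::asymp} is the arm exponent of~\cite{SW01}. At $p=0$, the proposition has the form conjectured for $\kappa\le4$ in~\cite[Section~1.3]{HLW26}, evaluated at $\kappa=6$.

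\paragraph*{Outline.}
Section~\ref{sec::CG} is deterministic: we prove Proposition~\ref{prop::BPZ} and compute the degenerations of $\LZ_S$. In Section~\ref{sec::perco}, we derive the same degenerations for percolation, as well as the maximum principle. In Section~\ref{sec::proof}, we prove Theorem~\ref{thm::main}, Corollary~\ref{cor::cardy} and Proposition~\ref{prop::asymp}.

\section{Coulomb gas integrals}\label{sec::CG}
We fix $N$ and $r_0$, and we only consider $r\le r_0$. Constants may depend on $N$ and $r_0$. To obtain bounds that are uniform in the profile, we work with the differences
\[
\LY_S=\LZ_S-\LZ_{S+6},\qquad y_S=w_S-w_{S+6}.
\]

\paragraph*{Two degenerations.}
A configuration is \emph{$L$-pinched} at two consecutive marked points $x<x'$ of one side if $L(x'-x)$ is at most $r$, and at most the distance from $\{x,x'\}$ to the other marked points of this side, translates included. Given a profile $S$, we then set
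\[
\theta=\begin{cases}0&\text{if $x,x'$ are both sources or both sinks},\\ 1&\text{if $x$ is a sink and $x'$ is a source},\\ \zeta\text{ (bottom side)},\ \zeta^{-1}\text{ (top side)}&\text{if $x$ is a source and $x'$ is a sink}.\end{cases}
\]
If $\theta\ne0$, let $S'$ be the profile for the configuration without $x,x'$ that agrees with $S$ outside $[x,x']+2\pi\Z$.

A configuration is \emph{$L$-thin} if $r\le1/L$ and the real parts of any two marked points of the strip differ by at least $Lr$. We then denote by $\lambda_*$ the link pattern for which $S_{\lambda_*}$ takes values in $\{0,1\}$.

\begin{proposition}\label{prop::bdry}
The following hold uniformly over configurations and profiles, with $o(1)\to0$ as $L\to\infty$.
\begin{enumerate}
\item[(i)] $|\LY_S|\le C$.
\item[(ii)] For $L$-pinched configurations, $\LY_S=\theta\LY_{S'}+o(1)$.
\item[(iii)] For $L$-thin configurations, $\LY_S=y_S(\lambda_*)+o(1)$.
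\end{enumerate}
\end{proposition}

We bound the integrand in Section~\ref{subsec::bound} and prove Proposition~\ref{prop::BPZ} in Section~\ref{subsec::BPZ}. We sum the phases in Section~\ref{subsec::phases} and prove Proposition~\ref{prop::bdry} in Section~\ref{subsec::bdry}.

\subsection{A uniform bound}\label{subsec::bound}
We use the rescaled coordinate $\hat x=\pi x/r$, whose period is $\Lambda=2\pi^2/r$. Put $\phi=\prod_{m\ge1}(1-\ee^{-m\Lambda})$. Jacobi's imaginary transformation gives $\eta=\sqrt{\pi/r}\,\ee^{-\Lambda/24}\phi$ and, for $t=\hat p-\hat p'\in[0,\Lambda]$,
\begin{equation}\label{eqn::modular}
E(p,p')=\frac r{\pi\phi^2}\,\ee^{t(\Lambda-t)/(2\Lambda)}\prod_{l\in\Z}\big(1\mp\ee^{-|t+l\Lambda|}\big).
\end{equation}
The sign is $-$ for points on the same side and $+$ otherwise.

Let $\bs v$ be a set of $N$ screening points modulo $2\pi$, each on either side. Let $k$ be a periodic step function with odd integer values, which jumps by $2\sigma_p$ at each marked or screening point $p$. Define $\|k\|=\max|k|$ and
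\[
\LH(k)=\frac1{24}\int_0^\Lambda(k^2-1)\,\ud\hat x\ge0,\qquad
\LI(\bs v,k)=\phi^{2N-1}\ee^{-\LH(k)}\prod_{\{p,p'\}}\prod_{l\in\Z}\big(1\mp\ee^{-|\hat p-\hat p'+l\Lambda|}\big)^{\sigma_p\sigma_{p'}/3}.
\]
If $\bar k$ is the mean of $k$, then $\int_0^\Lambda(k-\bar k)^2\ud\hat x=-4\sum_{\{p,p'\}}\sigma_p\sigma_{p'}\,t(\Lambda-t)/\Lambda$, with $t$ as in~\eqref{eqn::modular}. Moreover $\sum_{\{p,p'\}}\sigma_p\sigma_{p'}=-3N$. Hence
\begin{equation}\label{eqn::ZI}
\frac{\sqrt{\pi/r}}\eta\,\Psi\,\ee^{-(\pi\bar k)^2/(12r)}\,\ud\bs v=\LI(\bs v,k)\,\ud\hat{\bs v}.
\end{equation}

For $(\bs u,m)$ as in~\eqref{eqn::Z}, define the periodic functions
\[
h(x)=m+\#\{\text{tails containing }x\},\qquad s=1+S+2h.
\]
Then $s$ jumps by $\sigma_p$ at $p$, and $\int_0^{2\pi}s=2\pi+X+4\pi m$. So the two Gaussians in~\eqref{eqn::Z} are those of~\eqref{eqn::ZI} for $k=2s-3$ and for $k=2s+3$. Therefore
\begin{equation}\label{eqn::Zc}
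\LZ_S=\Bc^{-N}\int\sum_kc_S(\bs v,k)\,\LI(\bs v,k)\,\ud\hat{\bs v},
\end{equation}
where $c_S(\bs v,k)$ is the sum of $\pm\omega^{\nu+Qm}$ over all $(\bs u,m)$ such that $\bs u$ reduces to $\bs v$ and $k=2s\mp3$. For fixed $S$, the number of terms is polynomial in $\|k\|$. The next lemma thus shows that~\eqref{eqn::Z} converges absolutely. It also shows that $\LZ_{S+2l}\to0$ as $l\to+\infty$, since only $\|k\|\ge 4l-O(1)$ contributes.

\begin{lemma}\label{lem::bound}
We have $\int\sum_k\ee^{\|k\|+\LH(k)/2}\,\LI(\bs v,k)\,\ud\hat{\bs v}\le C$.
\end{lemma}
\begin{proof}
The case $N=0$ is immediate. Let $N\ge1$, and work in the rescaled coordinate. Fix $d\in(0,1]$ such that $4Nd\le\Lambda/2$ for all $r\le r_0$. The components of the $d$-neighborhood of the real parts of the marked points are called \emph{windows}, and the complementary intervals \emph{necks}. It suffices to bound the integral when we prescribe the side of each screening point and its window or neck. Up to a constant, the double product in $\LI$ is at most the product of $|p-p'|^{\sigma_p\sigma_{p'}/3}$ over the pairs lying in the same window and on the same side.

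On a neck, $k$ decreases by steps of $4$. Hence $k^2-1\ge8$ on all but at most one of the intervals cut out by the screening points. The integral of $\exp(-\frac1{48}\int(k^2-1))$ over the screening points of a neck is therefore bounded, whatever its length. On the windows, the same exponential is at most $C\ee^{-c\|k\|^2}$, which controls the sum over $k$.

It remains to integrate over the screening points $v_1,\dots,v_i$ on one side of one window. Suppose first that this side contains $2i$ marked points $x_a$. We use the confluent Cauchy determinant
\[
\frac{\prod_{a<b}|x_a-x_b|\prod_{l<l'}|v_l-v_{l'}|^4}{\prod_{a,l}|x_a-v_l|^2}=\Big|\det\Big(\frac1{x_a-v_l},\ \frac1{(x_a-v_l)^2}\Big)_{a\le2i,\,l\le i}\Big|.
\]
Expand it along the $i$ pairs of columns and use the subadditivity of the cube root. This gives
\begin{equation}\label{eqn::pairing}
\prod_{\{p,p'\}}|p-p'|^{\sigma_p\sigma_{p'}/3}\le\sum\prod_{l=1}^i\mu_{a_lb_l}(v_l),\qquad \mu_{ab}(v)=\frac{|x_a-x_b|^{1/3}}{|v-x_a|^{2/3}|v-x_b|^{2/3}},
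\end{equation}
where the sum is over the ordered partitions of the marked points into pairs $\{a_l,b_l\}$. The integral of $\mu_{ab}$ over each of the three components of $\R\setminus\{x_a,x_b\}$ equals $\Bc$, so the bound follows. If the number of marked points is not $2i$, we restore the balance with auxiliary marked or screening points, placed at distances between $1$ and $C$ from the window and from each other. This changes the left side of~\eqref{eqn::pairing} by a bounded factor, and each $\mu_{ab}$ is bounded at an auxiliary screening point.
\end{proof}

\subsection{Proof of Proposition~\ref{prop::BPZ}}\label{subsec::BPZ}
\begin{proof}[Proof of Proposition~\ref{prop::BPZ}]
We first treat the integrand. Number the $3N$ points so that $p_1=x_j$. Write $H_{il}=H(p_i,p_l)$, $H'_{il}=\partial_{p_i}H_{il}$, $U_{il}=H'_{il}+\frac12H_{il}^2$ and $\LE=2\partial_r\log\eta$. The heat equation for theta functions and the addition formula for the Weierstrass zeta function give, for any choice of sides,
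\[
2\partial_r\log E(p_i,p_l)=U_{il}-3\LE,\qquad H_{1i}H_{1l}+H_{i1}H_{il}+H_{l1}H_{li}=U_{1i}+U_{1l}+U_{il}-3\LE.
\]
Let $\mathcal A=3\partial_{p_1}^2+\sum_{i\ne1}H_{i1}\partial_{p_i}-\partial_r$. Then
\[
\frac{\mathcal A\Psi}\Psi=\frac12\sum_{i\ne1}\sigma_iH'_{1i}+\frac1{12}\Big(\sum_{i\ne1}\sigma_iH_{1i}\Big)^2+\frac16\sum_{i\ne1}\sum_{l\ne i}\sigma_i\sigma_lH_{i1}H_{il}-\frac16\sum_{i<l}\sigma_i\sigma_l(U_{il}-3\LE).
\]
The terms that involve two given indices $i,l\ne1$ add up to $\frac16\sigma_i\sigma_l(U_{1i}+U_{1l})$. As the total charge vanishes, their sum is $-\frac16\sum_{i\ne1}\sigma_i(1+\sigma_i)U_{1i}$. Adding the other terms, we find
\[
\frac{\mathcal A\Psi}\Psi=\sum_{i\ne1}\frac{\sigma_i(1-\sigma_i)}6H'_{1i}-\frac\LE2.
\]
The coefficient is $0$ for marked points and $-1$ for screening points. Next, $X+\sum_i\sigma_ip_i$ is constant, and each Gaussian in~\eqref{eqn::Z} divided by $\sqrt r$ is a solution $K$ of $\partial_rK=3\partial_X^2K$. The terms containing $\partial_XK$ in $\mathcal A(\Psi K)$ cancel, because $6\partial_{p_1}\log\Psi=\sum_{i\ne1}\sigma_iH_{1i}$. Thus
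\begin{equation}\label{eqn::exact}
\LL_j(\Psi K/\eta)=-\sum_{l=1}^N\partial_{u_l}\big(H(u_l,x_j)\Psi K/\eta\big).
\end{equation}

We now move the screening points into the strip. For small $\epsilon>0$, consider the contours
\begin{equation}\label{eqn::contours}
u_l=z_l+t\pm\ii\epsilon\frac t{1+t},\qquad t>0,
\end{equation}
with $+$ on the bottom side and $-$ on the top side. These contours and all their translates are disjoint. Hence $\Psi$ has a holomorphic branch on their product, obtained by continuation from real $u_l$ slightly larger than $z_l$. By Cauchy's theorem and the Gaussian decay, the integral does not depend on $\epsilon$. Let $\epsilon\to0$. On the bottom side, passing above a marked point produces the factor $\omega$, and passing above the end of a nested tail produces $\omega^{-2}=\omega$. On the top side the factors are conjugate. So the branch tends to $\omega^\nu\Psi$, and by dominated convergence~\eqref{eqn::Z} equals the contour integral.

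Finally, replace each contour by the one which comes from infinity along it, turns around $z_l$ on a small circle, and goes back. This multiplies the integral by a nonzero constant. The new contours avoid the marked points and can be kept fixed when the configuration varies slightly. Hence $\LZ_S$ is smooth, and the right side of~\eqref{eqn::exact} integrates to zero.
\end{proof}

\subsection{Summation of the phases}\label{subsec::phases}
In this subsection, all points have distinct real parts modulo $2\pi$. Given $(\bs u,m)$, we draw $h(x)$ disjoint \emph{threads} above each $x$. From the bottom to the top, they are: the bottom tails containing $x$, the most recent first; then $m$ bi-infinite threads; then the top tails containing $x$, the most recent last. For a screening point $v$, let $a(v)$ be the number of threads above its tail where this tail ends. We write $[n]=(1-\omega^n)/(1-\omega)$.

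\begin{lemma}\label{lem::stack}
\begin{enumerate}
\item[(i)] Fix the real parts of the screening points modulo $2\pi$, but not their sides, and fix $h\ge0$. The map $(\bs u,m)\mapsto(a(v))_v$ is a bijection onto $\prod_v\{0,\dots,h(v-)-1\}$.
\item[(ii)] The phase $\omega^{\nu+Qm}$ is the product of the following weights: $\omega^{h(x-)}$ for a bottom marked point $x$; $1$ for a top sink; $-\omega^{s(x-)}$ for a top source $x$; $\omega^{a(v)}$ for a bottom screening point $v$; and $-\omega^{a(v)+1-s(v-)}$ for a top screening point $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given the numbers $a(v)$, draw $h$ threads as follows. At each source, a thread starts next to the side of that source. At $v$, the thread with $a(v)$ threads above it ends. The picture is periodic. No thread is half-infinite, since its translates would make $h$ unbounded. So the threads are tails or are bi-infinite, and they are ordered as above because they do not cross. This inverts the map in (i).

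For a tail $T=(z,u)$, let $b_T$ and $b_T'$ be the numbers of bottom and top marked points in $(z,u)$. Let $e_T$ and $e_T'$ be the numbers of tails ending in $(z,u)$ below and above $T$. Modulo $3$, a bottom tail contributes $b_T+e_T$ to $\nu$. A top tail contributes $-b_T'-e_T'\equiv b_T+e_T+s(z+)-s(u-)$, because every jump of $s$ equals $1$ modulo $3$. Counting incidences in two ways,
\[
\sum_T(b_T+e_T)+Qm\equiv\sum_{x\text{ bottom}}h(x-)+\sum_va(v),
\]
since $Q$ is congruent to the number of marked and screening points on the bottom side. As $s(z+)=s(z-)+1$, this is (ii).
\end{proof}

\begin{lemma}\label{lem::coeff}
We have $|c_S-c_{S+6}|\le C$. Moreover, let $x<x'$ be consecutive marked points of one side. Place one screening point immediately to the left of them, between them, or immediately to the right of them, keeping the other screening points and the values of $k$ outside this group fixed. The sum of the three coefficients $c_S$ is $\theta$ times the coefficient $c_{S'}$ with the group erased.
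\end{lemma}
\begin{proof}
Fix $\bs v$ and a generic $x_0$. Let $A(n)$ be the sum of $\omega^{\nu+Qm}$ over the $(\bs u,m)$ that reduce to $\bs v$ and have $h(x_0)=n$. Then $c_S(\bs v,k)=\pm A(n)$, where $k(x_0)=2(1+S(x_0)+2n)\mp3$. Let $A_{\mathrm{bot}}$ be the same sum when the top side is ignored. By Lemma~\ref{lem::stack},
\[
A_{\mathrm{bot}}(n)=\one\{g\ge0\}\prod_x\omega^{g(x-)}\prod_v[g(v-)].
\]
The products are over the bottom points, $g(x_0)=n$, and $g$ jumps by $+1$ at bottom sources and by $-1$ at bottom screening points. Define $A_{\mathrm{top}}$ by the same formula on the top side, where $Q$ is replaced by $-Q$. In the convolution $A'=A_{\mathrm{bot}}*\overline{A_{\mathrm{top}}}$, the sum over $m$ with weight $\omega^{Qm}$ occurs twice. Hence $A(n)=A'(n)-\omega^QA'(n-1)$. Both $A_{\mathrm{bot}}$ and $A_{\mathrm{top}}$ are bounded, vanish for $n<0$ and are $3$-periodic for $n\ge N$. So $A(n)-A(n-3)$ is bounded, which is the first claim.

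For the second claim, take $x_0$ outside the group and let $n\ge0$ be the value of $g$ to its left. The sum of the three factors contributed by the group to $A_{\mathrm{bot}}$ or $A_{\mathrm{top}}$ is
\begin{align*}
\text{sink, sink:}&\quad\omega^{2n}[n](\omega^{-2}+\omega^{-1}+1)=0,\\
\text{source, source:}&\quad\omega^{2n-1}\big([n]+\omega[n+1]+\omega^2[n+2]\big)=0,\\
\text{sink, source:}&\quad\omega^{2n}\big((\omega^{-2}+\omega^{-1})[n]+[n+1]\big)=1,\\
\text{source, sink:}&\quad\omega^{2n-1}\big([n]+(\omega+\omega^2)[n+1]\big)=\zeta.\qedhere
\end{align*}
\end{proof}

We turn to the terms that survive in a thin annulus. Let $N\ge1$. The real parts of the marked points cut the circle into $2N$ \emph{gaps}. Let $k$ be alternately $+1$ and $-1$ on the gaps, which can be done in two ways. A marked point where $k$ goes from $-1$ to $1$ is an \emph{up step}, and the others are \emph{down steps}. Next to each down step, place one screening point in one of three positions: on the same side to its left, on the same side to its right, or on the opposite side. In the last case, $c_S$ does not depend on the order of the two real parts.

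\begin{lemma}\label{lem::thinsum}
The sum of $c_S$ over these $2\cdot3^N$ choices is $w_S(\lambda_*)$.
\end{lemma}
\begin{proof}
Whether $k=2s-3$ or $k=2s+3$, we have $s\equiv1$ modulo $3$ to the left of an up step and $s\equiv2$ to the left of a down step. Let $n$ be the value of $h$ to the left of the step. By Lemma~\ref{lem::stack}(i), we may choose freely which thread ends at each down step, and then sum over the positions that are compatible with the side of this thread.

Suppose that the thread comes from the left, with $i\in\{0,\dots,n-1\}$ threads above it. If it belongs to the side of the marked point, there are two positions. Otherwise there is one. By Lemma~\ref{lem::stack}(ii), the total weight of the step is the same in the two cases:
\[
\begin{array}{l|l|l}
&\text{same side}&\text{opposite side}\\\hline
\text{bottom point}&\omega^{n+i-1}+\omega^{n+i}&-\omega^{n+i+1}\\
\text{top sink}&-\omega^{i-1}-\omega^{i+1}&\omega^i\\
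\text{top source}&\omega^{i-1}+\omega^{i+1}&-\omega^i
\end{array}
\]
A source may also end its own tail, with weight $\omega^{2n}$ on the bottom side and $1$ on the top side. The sum therefore factorizes over the marked points, with the following factors:
\[
\begin{array}{l|c|c|c|c}
&\text{bottom sink}&\text{bottom source}&\text{top sink}&\text{top source}\\\hline
\text{up step}&\omega^n&\omega^n&1&-\omega\\
\text{down step}&-\omega^{n+1}[n]&-\omega^{n+1}[n-1]&[n]&-\omega[n-1]
\end{array}
\]

Each marked point $x$ is adjacent to one gap where $S$ is even. Let $e_x$ be the value of $e=-S/2$ on this gap, and let $\epsilon_x$ be the jump of $S$ at $x$. Call $x$ an \emph{opener} if this gap is on its left, and a \emph{closer} otherwise. Put $t_x=\omega^{e_x}$ for a bottom opener, $t_x=-\omega^{e_x-\epsilon_x}$ for a bottom closer, $t_x=1$ for a top sink and $t_x=-\omega$ for a top source.

If $k=2s-3$, then $h=e$ on the even gaps and the down steps are the closers. If $k=2s+3$, then $h=e-1$ on the even gaps and the down steps are the openers. In the latter case, a negative value of $h$ on an odd gap is excluded by a factor $[0]=0$. From the table, the sum in the statement is
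\[
\prod_xt_x\;\Big(\one\{e\ge0\}\prod_{\text{closers}}[e_x+\epsilon_x]-(-1)^{n_0}\one\{e\ge1\}\prod_{\text{openers}}[e_x-\epsilon_x]\Big).
\]
The two products in the bracket are equal. Indeed, consider an odd gap, with values $e'$ and $e''$ of $e$ on its left and right. If $e'=e''$, its closer and its opener contribute the same factor. If $e''=e'\pm1$, they contribute $[e']$ and $[e'']$, and the products agree by periodicity. Since $n_0$ is even, the bracket vanishes unless $\min e=0$. If $\min e=0$ and $e$ is not constant, some gap has $e'=0$ and $e''=1$, and the bracket vanishes again.

If $e\equiv0$, then $[1]=1$ and $[-1]=-\omega^{-1}$ show that all marked points contribute $1$, with two exceptions. A bottom sink which is a closer contributes $-\omega^{-1}=\zeta$, and a top source which is an opener contributes $-\omega=\zeta^{-1}$. On the other hand, $\lambda_*$ joins each opener to the next closer. It has an orientation with profile $S$ exactly when $e\equiv0$, and the product of these contributions is then its weight in~\eqref{eqn::w}.
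\end{proof}

\subsection{Proof of Proposition~\ref{prop::bdry}}\label{subsec::bdry}
\begin{proof}[Proof of Proposition~\ref{prop::bdry}]
By~\eqref{eqn::Zc} and Lemma~\ref{lem::coeff}, $\LY_S$ is the integral of a uniformly bounded function against the measure $\LI\,\ud\hat{\bs v}$. So (i) follows from Lemma~\ref{lem::bound}, and we may discard sets of small mass. We work in the rescaled coordinate.

\medbreak
For (ii), let $\epsilon=x'-x$. Fix a large number $R$. For $L$ large, the other marked points of this side are at distance at least $\rho=R^3\epsilon$, and $\rho\le d$. We distinguish three cases according to the screening points of this side.
\begin{itemize}
\item None of them is within $R\epsilon$ of $x$. Move $x'$ to $x+R\epsilon/2$. This multiplies $\LI$ by at least $cR^{1/3}\ee^{-\|k\|}$. By Lemma~\ref{lem::bound} for the new configuration, this case has mass $O(R^{-1/3})$.
\item At least two of them are within $R^2\epsilon$ of $x$. In each term of~\eqref{eqn::pairing}, one of these two is assigned a pair other than $\{x,x'\}$. For such a pair, the integral of $\mu_{ab}$ over this neighborhood is $O((R^2\epsilon/\rho)^{1/3})$. By the proof of Lemma~\ref{lem::bound}, this case has mass $O(R^{-1/3})$.
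\item One of them, $v$, is within $R\epsilon$ of $x$, and no other is within $R^2\epsilon$. The charges of $x,x',v$ add up to zero. Hence $\LI=\mu_{xx'}(v)\,\LI'\,\ee^{O(\|k\|/R)}$, where $\LI'$ is the density with these three points erased. Each of the three positions of $v$ gives $\mu_{xx'}$ the mass $\Bc+O(R^{-1/3})$. As in the second case, the restriction on the other points can be dropped at a cost $O(R^{-1/3})$.
\end{itemize}
Lemma~\ref{lem::coeff} now gives $\LY_S=\theta\LY_{S'}+O(R^{-1/3})$, and (ii) follows.

\medbreak
For (iii), suppose first that $N=0$. Only $k=\pm1$ contributes in the limit, and $c_S(1)+c_S(-1)=\one\{S\le1\}-\one\{S\le-2\}=w_S(\lambda_*)$. Let $N\ge1$. By Lemma~\ref{lem::bound}, we may assume $\LH(k)\le\sqrt L$, so that $|k|=1$ outside a set of length $3\sqrt L$. As $k$ decreases by steps of $4$ in each gap, every screening point is within $3\sqrt L$ of a marked point. Across a marked point with $i$ screening points, $k$ changes by $2-4i$, so $i\le1$. These are the arrangements of Lemma~\ref{lem::thinsum}. The factors of $\LI$ that involve different groups tend to $1$, and so does $\phi$. Between a down step and its screening point, $|k|=3$. Each of the three positions thus contributes in the limit one of the integrals
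\[
\int_0^\infty\ee^{-t/3}(1-\ee^{-t})^{-2/3}\,\ud t=\Bc,\qquad\int_\R\ee^{-|t|/3}(1+\ee^{-|t|})^{-2/3}\,\ud t=\Bc.
\]
Applying Lemma~\ref{lem::thinsum} to $S$ and to $S+6$ completes the proof.
\end{proof}

\section{Percolation in annulus}\label{sec::perco}
In this section, we show that $\E^\delta[y_S]$ has the properties listed in Proposition~\ref{prop::bdry}, and that its distance to $\LY_S$ obeys a maximum principle.

\subsection{Preliminaries}
Besides the FKG and BK inequalities, we use the following known results on simply connected domains. They are due to Smirnov~\cite{Smi01} and Camia and Newman~\cite{CN07}; see~\cite{KS17} for domains that converge in the Carath\'eodory sense.

\paragraph*{Crossing estimates.}
The crossing probability of a conformal rectangle converges to Cardy's function of its modulus. We apply this to images under $\varphi^\delta$ of fixed subsets of the strip, and we always describe events in the strip. In particular, a rectangle of large aspect ratio is crossed in the short direction with probability close to $1$. A boundary half-annulus with radii $\epsilon<\rho$ has a blue crossing with limiting probability at most $C(\epsilon/\rho)^{1/3}$. By FKG, an annulus whose radii have ratio $2$, intersected with the strip, has a blue crossing with probability at most $p_0<1$ when $\delta$ is small.

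\paragraph*{Annulus $\SLE_6$.}
In a simply connected domain, the interface converges to chordal $\SLE_6$. In $\Omega^\delta$, the interface started from $x_j$ and stopped near $x_j$ only sees a simply connected subdomain. By the locality of $\SLE_6$~\cite{Zha04,Dub04}, its limit is an annulus $\SLE_6$. This means that the slit domain is conformally equivalent to the configuration $\bs{x}_t$ with modulus $r-t$ and with
\[
\ud x_j=\sqrt6\,\ud B_t,\qquad\ud x_i=H(x_i,x_j)\,\ud t\quad(i\ne j),
\]
where $B$ is a Brownian motion. The generator of $\bs{x}_t$ is $\LL_j$. Let $\tau$ be the exit time of $\bs{x}_t$ from a small ball. In a Skorokhod coupling, the unexplored lattice domains at the corresponding times almost surely form an approximation of $\bs{x}_\tau$.

\subsection{A priori estimates}
Write $|\lambda|=\max S_\lambda$. The sources determine the orientation of the arcs, so $|w_S(\lambda)|\le2^{|\lambda|}$. The following estimate is of the type proved in~\cite{Aiz97}.

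\begin{lemma}\label{lem::tail}
There are $c,C>0$ such that, for every approximation, every integer $M\ge2$ and all small $\delta$,
\[
\PP^\delta[|\lambda|\ge k]\le\exp(CM^2-cMk)\qquad\text{for all }k.
\]
In particular, all exponential moments of $|\lambda|$ are bounded in the limit, uniformly over configurations with $r\le r_0$. Every subsequential limit $P$ of the law of $\lambda$ satisfies $P[|\lambda|\ge k]\le C\ee^{-ck^2}$.
\end{lemma}
\begin{proof}
Cut one period into $M$ rectangles of width $2\pi/M$. If $|\lambda|\ge k$, each of them is crossed horizontally by at least $k-3N$ interfaces, hence by $l\ge k/2-C$ disjoint blue paths. Cover the vertical median of a rectangle by $K\le CM$ segments of length $1/M$. Each blue path joins one of these segments to distance $\pi/M$. By the BK inequality, the probability of $l$ disjoint crossings is at most $\binom{l+K}Kp_0^l\le(1-\sqrt{p_0})^{-K-1}p_0^{l/2}$. The rectangles are independent, which gives the bound. For the last claim, choose $M$ to be a small multiple of $k$.
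\end{proof}

Define the \emph{discrepancy}
\begin{equation}\label{eqn::D}
D_S(\bs{x})=\sup\ \limsup_{\delta\to0}\big|\E^\delta[y_S]-\LY_S(\bs{x})\big|,
\end{equation}
where the supremum is over all approximations of $\bs{x}$.

\begin{lemma}\label{lem::Dbdry}
Uniformly over profiles and configurations with $r\le r_0$, we have $D_S\le C$. As $L\to\infty$, we have $D_S\le|\theta|D_{S'}+o(1)$ for $L$-pinched configurations, and $D_S=o(1)$ for $L$-thin configurations.
\end{lemma}
\begin{proof}
The first claim follows from Proposition~\ref{prop::bdry}(i) and Lemma~\ref{lem::tail}. By the same lemma, events of small probability can be ignored.

In an $L$-pinched configuration, with probability $1-O(L^{-1/3})$, the cluster of the boundary arc $(x,x')$ stays within distance $L(x'-x)/2$ of it. The link pattern then consists of a short arc from $x$ to $x'$ and of the link pattern $\lambda'$ obtained by switching the color of $(x,x')$. On this event $y_S(\lambda)=\theta y_{S'}(\lambda')$.

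In an $L$-thin configuration, with probability $1-o(1)$, the rectangle above each gap has a vertical crossing in the color of its bottom side. Such a crossing meets the interfaces at most once, at its top end. Then $S_\lambda\le1$, so $\lambda=\lambda_*$. We conclude by Proposition~\ref{prop::bdry}(ii) and (iii).
\end{proof}

\subsection{Maximum principle}
In the next lemma, $O$ is an open set of configurations along which profiles are transported. The function $D$ is either $D_S$, or the quantity~\eqref{eqn::D} with $y_S$ and $\LY_S$ replaced by the same finite linear combination over several profiles.

\begin{lemma}\label{lem::max}
Let $\psi$ be smooth and bounded on $O$, and let $O'=O\cap\{r\le r_1\}$ with $r_1\le r_0$. Suppose that at each point of $O'$ we have $\LL_j\psi>0$ for some $j$. Then no maximizing sequence for $D+\psi$ on $O'$ has a limit point in $O'$.
\end{lemma}
\begin{proof}
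We write the proof for $D=D_S$. Let $A$ be the supremum, and suppose that a maximizing sequence converges to a point of $O'$. For some $j$ and $c>0$, we have $\LL_j\psi\ge c$ in a small ball around this point. Take a term $\bs{x}$ of the sequence and an approximation of it. Explore the interface from $x_j$ up to the exit time $\tau$ of the ball. If $\bs{x}$ is close to the center, then $\E[\tau]\ge c'>0$. Also $\bs{x}_\tau\in O'$, because the modulus decreases.

The weight $y_S$ only depends on isotopy classes. Hence its conditional expectation given the exploration is the expectation of the transported weight in the unexplored domain. These conditional expectations are uniformly integrable by Lemma~\ref{lem::tail}. By Proposition~\ref{prop::BPZ}, we have $\LY_S(\bs{x})=\E[\LY_S(\bs{x}_\tau)]$. Since $D(\bs{x}_\tau)\le A-\psi(\bs{x}_\tau)$, Fatou's lemma and It\^o's formula give
\[
D(\bs{x})\le A-\E[\psi(\bs{x}_\tau)]\le A-\psi(\bs{x})-cc'.
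\]
This contradicts the choice of the sequence.
\end{proof}

\section{Proof of the main results}\label{sec::proof}
Let $\mm_N(r_0)$ be the supremum of $D_S(\bs{x})$ over all configurations with $2N$ marked points and $r\le r_0$, and over all profiles. It is finite by Lemma~\ref{lem::Dbdry}. We show in Sections~\ref{subsec::induction} and~\ref{subsec::base} that it vanishes, and we then derive the statements of the introduction.

\subsection{Removing two marked points}\label{subsec::induction}
\begin{lemma}\label{lem::induction}
For $N\ge1$, we have $\mm_N(r_0)\le\mm_{N-1}(r_0)$.
\end{lemma}
\begin{proof}
Suppose that $\mm_N-\mm_{N-1}=2\epsilon>0$. By Lemma~\ref{lem::Dbdry}, we can fix $L$ such that $D_S\le\mm_N-\epsilon$ for all configurations that are $L$-pinched or $L$-thin. Call these configurations good. Take any configuration $\bs{x}$ with modulus $r\le r_0$ and any profile $S$. Let $\rho$ be the smallest distance between two marked points of the same side, and put $\ell=\min(\rho,r)$ and $L'=5N^2L$. We choose a displacement $\bs b$ of the marked points as follows.
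\begin{itemize}
\item If $\rho\le L'r$, we move a closest pair towards its midpoint until its distance is $\ell/(8L)$.
\item If $\rho>L'r$, we translate all top points by the same amount in $[0,L'r]$, so that all real parts differ by at least $2Lr$. This is possible because each of the at most $N^2$ pairs of points on opposite sides excludes a set of length at most $4Lr$.
\end{itemize}
In both cases $|\bs b|\le C\ell$. Put $t_0=1/(2r_0)$. Consider the tube of configurations with modulus $r-t\ell^2$ and with marked points displaced by $t\bs b/t_0+\ell\bs\xi/(32L)$, where $0\le t<t_0$ and $\bs\xi$ is in the open unit ball of $\R^{2N}$. In this tube, the modulus is at least $r/2$, and the distances on each side are at least $\ell/(16L)$. The configurations with $t$ close to $t_0$ are good. By~\eqref{eqn::modular}, we have $|H(x_i,x_j)|\le C/\ell$ in the tube. Hence, in the coordinates $(t,\bs\xi)$,
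\[
\ell^2\sum_j\LL_j=2N\partial_t+3(32L)^2\sum_j\partial_{\xi_j}^2+\bs a\cdot\nabla_{\bs\xi},\qquad|\bs a|\le C,
\]
where $C$ depends only on $N,L,r_0$.

Let $g=1-|\bs\xi|^2$ and $\psi=\epsilon\,\ee^{K(t-t_0)}g^2$. Then $\sum_j\LL_j\psi$ is at least a positive multiple of $2NKg^2-Cg+|\bs\xi|^2$. This is positive for some $K=K(N,L,r_0)$. By Lemma~\ref{lem::max} with $r_1=r$, a maximizing sequence for $D_S+\psi$ in the tube accumulates only where $|\bs\xi|=1$ or $t=t_0$. In the first case $\psi\to0$. In the second case $D_S\le\mm_N-\epsilon$ and $\psi\le\epsilon$. Thus $D_S+\psi\le\mm_N$ in the tube, and in particular $D_S(\bs{x})\le\mm_N-\epsilon\,\ee^{-Kt_0}$. As $\bs{x}$ and $S$ are arbitrary, this contradicts the definition of $\mm_N$.
\end{proof}

\subsection{The annulus without marked points}\label{subsec::base}
\begin{lemma}\label{lem::base}
We have $\mm_0(r_0)=0$.
\end{lemma}
\begin{proof}
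Let $D(r)$ be the supremum of $D_m$ over the constant profiles $m\in\Z$, at modulus $r$. By Lemma~\ref{lem::Dbdry}, $D(r)\to0$ as $r\to0$. By Lemma~\ref{lem::induction}, $\mm_1(r)\to0$ as well.

Fix $m$, and assume by symmetry that the bottom side is yellow. Mark the bottom points $0$ and $x\in(0,2\pi)$, and color $(0,x)$ blue. Put $S^\pm=m\pm\one_{(0,x)}$. We compare the combinations $\LZ_{S^-}-\omega\LZ_{S^+}$ and $w_{S^-}-\omega w_{S^+}$ with $\LZ_m$ and $w_m$, for small $x$ and for $r$ in a compact subset of $(0,r_0]$.
\begin{itemize}
\item In $\LZ_{S^-}-\omega\LZ_{S^+}$, the integrals over $u>x$ cancel, because $X$ is the same and $\nu$ differs by one. The integral over $(0,x)$ is $\LZ_m+O(x)$, uniformly in $m$.
\item Let $j'$ be the number of non-contractible loops after closing the interface from $0$ to $x$ along the arc $(0,x)$. Using $\zeta-\omega=1$ and $-\omega\zeta=1$, we find $w_{S^-}-\omega w_{S^+}=\binom{j'}{(j'+m)/2}$. The number $j'$ equals the number of non-contractible loops before the recoloring, unless some blue non-contractible circuit uses the arc $(0,x)$. This requires two disjoint blue arms from the arc, which has probability $O(x^{2/3})$ by the BK inequality. By Lemma~\ref{lem::tail} and H\"older's inequality, the expectation differs from that of $w_m$ by $O(x^{1/2})$.
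\end{itemize}
Let $\widetilde D_m(r,x)$ be the discrepancy of the combination $y_{S^-}-\omega y_{S^+}$. We have shown that, locally uniformly in $r$,
\begin{equation}\label{eqn::neumann}
D(r)\le\sup_m\widetilde D_m(r,x)+Cx^{1/2}\qquad\text{and}\qquad\widetilde D_m(r,x)\le D(r)+Cx^{1/2}.
\end{equation}
Moreover, Lemma~\ref{lem::Dbdry} gives $\widetilde D_m(r,x)\le2D(r)+o(1)$ as $x\to2\pi$.

Choose a smooth function $g:(0,2\pi)\to[1/2,2]$ which is nonincreasing on $(0,\pi]$ and nondecreasing on $[\pi,2\pi)$, with
\[
g(x)=1-\int_0^x\sin(t/2)^{-2/3}\,\ud t\quad\text{near }0,\qquad g=2\quad\text{near }2\pi.
\]
On functions of $r$ and of the difference $x$, the operator~\eqref{eqn::BPZ} is $\LL=3\partial_x^2+H(x,0)\partial_x-\partial_r$. By the product formula for $\Theta_1$, the difference $H(x,0)-\cot(x/2)$ has the sign of $\sin x$. Hence $\LL g\le3g''+\cot(x/2)g'$. The right side vanishes near both endpoints, so there is $K>0$ such that $\LL(\ee^{Kr}g)<0$.

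Suppose that $A=\sup_{r\le r_0}\ee^{-Kr}D(r)>0$, and apply Lemma~\ref{lem::max} to $\widetilde D_m$ and $\psi=-A\ee^{Kr}g$. The limit superior of $\widetilde D_m+\psi$ is at most zero as $r\to0$, as $x\to0$ and as $x\to2\pi$. Hence $\widetilde D_m(r,x)\le A\ee^{Kr}g(x)$ for all $m$, $r$ and $x$. The supremum defining $A$ is approached on a compact subset of $(0,r_0]$, so~\eqref{eqn::neumann} yields $A\le Ag(x)+Cx^{1/2}$. This fails for small $x$, because $1-g(x)$ is of order $x^{1/3}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm::main}}\label{subsec::inversion}
\begin{proof}[Proof of Theorem~\ref{thm::main}]
Let $P$ be a subsequential limit of the law of $\lambda$. By Lemmas~\ref{lem::tail}, \ref{lem::induction} and~\ref{lem::base}, the difference $\sum_\lambda w_S(\lambda)P_\lambda-\LZ_S$ does not change when $S$ is replaced by $S+6l$. Both terms tend to zero as $l\to+\infty$. This proves~\eqref{eqn::main} for $P$.

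We now invert this relation. The number $S_\mu(x)$ counts the lifted curves of $\mu$ that separate $x$ from $x+\ii r$. At each jump of $S_\mu$, the curve that starts or ends is the one nearest to the side of the marked point. So $S_\mu$ determines $\mu$, and there are at most $C(k+1)$ link patterns with $|\mu|\le k$. Every orientation of $\mu$ has profile at most $S_\mu$, with equality only for the leftward one, whose weight is $1$. Hence $\LM$ is unitriangular.

An orientation of $\mu$ with profile $S_\lambda$ is determined by the choice of a prescribed number of rightward loops, and this number is at most $|\mu|-|\lambda|$. Thus $|\LM_{\lambda\mu}|\le(1+|\mu|)^{|\mu|-|\lambda|}$. There are at most $2^{C(|\mu|+1)}$ increasing chains from $\lambda$ to $\mu$. The sum over these chains of the products of the absolute values of the entries of $\LM$ is therefore at most $(C+C|\mu|)^{|\mu|+1}$. This bound is summable against the Gaussian tail of $P$. So we may multiply the identity $(\LM P)_\mu=\LZ_{S_\mu}$ by $\sum_k(I-\LM)^k$ and rearrange, which gives~\eqref{eqn::inverse} with absolute convergence. In particular, $P$ depends neither on the subsequence nor on the approximation.

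Finally, suppose that all bottom points are sources and all top points are sinks. Only one link pattern has an orientation with such a profile. All its arcs cross, and its weight is $1$. The last claim thus follows from~\eqref{eqn::main}.
\end{proof}

\subsection{Proof of Corollary~\ref{cor::cardy} and of Proposition~\ref{prop::asymp}}
\begin{proof}[Proof of Corollary~\ref{cor::cardy}]
Color $I$ and $J$ blue and the complementary arcs $I^c,J^c$ yellow. Let $S=\one_I-\one_J$ and $W=\sum_l(-1)^lw_{S+2l}$. In $W$, each non-contractible loop has weight $\ii+\ii^{-1}=0$. If there is no such loop, three cases remain. If the two interfaces cross, there are both a blue crossing from $I$ to $J$ and a yellow crossing from $I^c$ to $J^c$, and $W=1=\zeta+\zeta^{-1}$. If only the blue crossing exists, then $W=\zeta$. If only the yellow one exists, then $W=\zeta^{-1}$. Therefore
\begin{equation}\label{eqn::W}
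\sum_{l\in\Z}(-1)^l\LZ_{S+2l}=\zeta\,\PP[I\leftrightarrow J]+\zeta^{-1}\PP[I^c\leftrightarrow J^c].
\end{equation}

The sources are $\alpha_2$ and $\beta_1$, and $Q=0$. Let $\mathcal J_S$ be the term $m=0$ of~\eqref{eqn::Z}, integrated only over $u\in(\alpha_2,\alpha_2+2\pi)$ and $v\in(\beta_1,\beta_1+2\pi)$. Adding $2\pi$ to $u$, adding $2\pi$ to $v$, or adding $1$ to $m$ has the effect of replacing $S$ by $S+2$, with the phases $\omega^2$, $\omega^{-2}$ and $1$ respectively. Since $(1-t)(1-\omega t)(1-\omega^2t)=1-t^3$, we get $\LY_S=\mathcal J_S$. So the left side of~\eqref{eqn::W} is $\frac12\sum_l(-1)^l\mathcal J_{S+2l}$. By Poisson summation, this equals
\[
\frac{\sqrt3}{\eta\,\Bc^2}\int_{\beta_1}^{\beta_1+2\pi}\!\!\int_{\alpha_2}^{\alpha_2+2\pi}\omega^{\one\{u>\alpha_1+2\pi\}-\one\{v>\beta_2\}}\,\Psi\,\vartheta(2u+2v-\alpha_1-\alpha_2-\beta_1-\beta_2)\,\ud u\,\ud v.
\]
Multiply~\eqref{eqn::W} by $2\zeta/\sqrt3$ and take the imaginary part. The right side becomes $\PP[I\leftrightarrow J]$, and the phases $1,\omega,\omega^{-1}$ become $1,0,-1$. Now translate the parts $u>\alpha_1+2\pi$ and $v>\beta_2$ by $-2\pi$, using $\vartheta(X+4\pi)=-\vartheta(X)$. This gives~\eqref{eqn::cardy}.

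For~\eqref{eqn::cardyhole}, color $I$ and $I'$ blue and the rest of the boundary yellow. The sources are $\alpha_1$ and $\alpha_2$. An orientation exists only if $\alpha_1$ is paired with $\alpha_4$ and $\alpha_2$ with $\alpha_3$, which is the crossing event. In $\sum_l\zeta^{2l}w_{S+2l}$, each of the two arcs has weight $\zeta$, on whichever side of the hole it passes. Each loop has weight $\zeta+\zeta^{-1}=1$. So this sum is $\omega$ times the indicator of the crossing event.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop::asymp}]
Let $S$ be a profile whose sources are $\alpha_1,\dots,\alpha_n$, so that $Q=-n$. Put $A=\int_0^{2\pi}S$. The link pattern with upward profile $S+2l$ has $\mathrm{wind}=-A-4\pi l$. So the quantity to be estimated is the entire function $G(p)=\sum_l\ee^{-\ii p(A+4\pi l)}\LZ_{S+2l}$.

Replacing $\LZ$ by $\LY$ in this sum multiplies it by $1-\ee^{12\pi\ii p}$. There are no top screening points, so the proof of Lemma~\ref{lem::coeff} shows that only bounded values of $h$ contribute to $\LY_{S+2l}$. For any complex $p$, we may therefore apply under the integral the Poisson formula
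\[
\sqrt{\frac\pi r}\sum_l\ee^{-\ii p(A+4\pi l)}\ee^{-\frac{(A+4\pi l+Y)^2}{12r}}=\frac{\sqrt3}2\sum_{p'\in p+\Z/2}\ee^{-3rp'^2+\ii p'Y+\ii(p'-p)A}.
\]
For $|p|\le1/12$, the terms $p'\ne p$ are smaller by a factor $O(\ee^{-r/2})$. Up to factors $1+O(\ee^{-r})$, we have $\eta=\ee^{-r/12}$, $E(x,x')=|2\sin\frac{x-x'}2|$ on the same side, and $E=\ee^{r/4}$ for opposite sides. Hence
\begin{equation}\label{eqn::G}
G(p)=\Delta(\bs\alpha)\Delta(\bs\beta)\,\ee^{-\frac{n^2-1}{12}r-3p^2r}\big(f(p;\bs\alpha)+O(\ee^{-r/2})\big)
\end{equation}
on the circle $|p|=1/12$, and inside it by the maximum modulus principle. Here $(1-\ee^{12\pi\ii p})f$ is entire. For $\Im p>0$, we can undo the difference, and we get
\[
f(p;\bs\alpha)=\frac{\sqrt3}{2\Bc^n}\,\frac{\ee^{-\ii\pi p}-\ee^{5\ii\pi p}}{1-\omega^{-n}\ee^{4\ii\pi p}}\int\prod_j\frac{\ee^{2\ii p(u_j-\alpha_j)}}{(2\sin\frac{u_j-\alpha_j}2)^{2/3}}\prod_{j<l}\bigg(\frac{\sin^2\frac{u_j-u_l}2}{\sin\frac{u_j-\alpha_l}2\,\sin\frac{\alpha_j-u_l}2}\bigg)^{2/3}\ud\bs u,
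\]
with the contours~\eqref{eqn::contours}.

The conformal map $z\mapsto\ii r-z$ exchanges the two sides and preserves $\mathrm{wind}$. By Theorem~\ref{thm::main}, it preserves $G$. Comparing the two expansions~\eqref{eqn::G}, we see that $f$ does not depend on $\bs\alpha$.

To evaluate $f$, take $\Re p$ large and turn the contours into the vertical rays $u_j=\alpha_j+\ii t_j$. The integral is then holomorphic, hence constant, for complex $\alpha_j$ with ordered real parts. Let $\Im(\alpha_j-\alpha_{j+1})\to+\infty$ for all $j$. The factor indexed by $j<l$ is bounded by $C\ee^{C(t_j+t_l)}$ and tends to $\ee^{(t_j-t_l)/3}$. The integral thus becomes a product of Beta integrals. With $b_j=2p+(2j-n)/3$, we obtain
\[
f(p)=\frac{\sqrt3}{2\Bc^n}\,\frac{\ii^n\sin3\pi p}{\sin\pi b_0}\prod_{j=1}^n\frac{\Gamma(1/3)\Gamma(b_j)}{\Gamma(1+b_{j-1})}
=\frac{\sqrt3}2\Big(\frac{\Gamma(2/3)}{\Gamma(1/3)}\Big)^n\,\Gamma(1+b_n)\Gamma(1-b_0)\,\frac{\sin\pi(3p+\frac n2)}{\pi\,b_0b_1\cdots b_n}.
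\]
By the reflection formula, the last fraction is $(3/2)^{n+1}/\big(\Gamma(1+\frac n2+3p)\Gamma(1+\frac n2-3p)\big)$. So $f=C_n$. This function has no zero in $|p|\le1/12$, and~\eqref{eqn::G} gives the claim.
\end{proof}

\end{document}
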